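\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\def\Cox{\hfill{QED}}
\def\st{:\,}
\def\P{{\bf P}}
\def\E{{\bf E}}

\begin{document}

\title{On independent percolation processes all of whose local limits
percolate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let the edges of $\Z^d$, $d\geq 3$, be open independently, with arbitrary
probabilities bounded away from $0$. We show that either some limit of
translates of the process has no infinite cluster, or the process is
supercritical in a strong sense: the infinite cluster is unique, survives
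thinning, percolates in slabs, and dominates Bernoulli percolation after
renormalization. Survival under thinning is proved on every bounded degree
graph of isoperimetric dimension greater than $2$. Thus, at the critical point
of any such graph, some local limit of the graph does not percolate. No
symmetry, stationarity or uniformity is assumed.
\end{abstract}

\section{Introduction}

Fix $\epsilon>0$. An {\bf environment} on a graph $G=(V,E)$ is a function
$p:E\to[\epsilon,1]$. Under $\P_p$, each edge $e$ is open with probability
$p_e$, independently of the others, and $\theta_x(p)$ is the probability that
the open cluster of $x$ is infinite. A {\bf local limit} of $(G,p)$ is a
rooted graph with an environment, obtained as the limit of $(G,p)$ seen from a
sequence of vertices $x_k$: for each $r$, the ball of radius $r$ around $x_k$
is eventually isomorphic to the one around the root, and the edge
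probabilities in it converge. Constant sequences are allowed. On $\Z^d$, the
local limits are the pointwise limits of translates of $p$. We will show that,
above two dimensions, a local limit without infinite clusters is the only thing
that can prevent $\P_p$ from behaving like supercritical Bernoulli percolation.

The problem comes from Benjamini, H\"aggstr\"om and Schramm (2000). With the
aim of ruling out infinite clusters at criticality, they looked for conditions
under which a random subgraph $Y$ of $\Z^d$ has critical probability
$p_c(Y)<1$. They considered the graph $Y(X,\epsilon)$ obtained by adding
$\epsilon$-Bernoulli percolation to a fixed $X$, which is our model with
$p_e\in\{\epsilon,1\}$. They found an example that percolates and has
$p_c(Y)=1$, and noticed that it contains large regions consisting of finite
clusters. They then conjectured that $Y$ resembles supercritical percolation
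whenever all components of $X$ are infinite, and proved this for $d=2$.
Benjamini and Tassion (2017) proved it for all $d$. That hypothesis says that
$\theta_x(p)=1$ for all $x$, and so it does not cover Bernoulli percolation
itself.

The critical problem was solved by other means. Kozma and Nitzan (2024)
reduced it to an inequality on finite graphs, which was established in Leder
(2026). OpenAI (2026) treated all quasi-transitive graphs with $p_c<1$, as
conjectured by Benjamini and Schramm (1996). On $\Z^d$, Wu and Yang (2026) gave
a short proof, and Feng (2026) obtained polynomial decay. These results depend
on symmetry, and without it there may be infinite clusters at criticality; see
Section 3. The theorems below contain both lines of work, for $d>2$, in one
statement that needs no symmetry.

Throughout, $G$ is infinite and connected, has degrees at most $\Delta$, and
satisfies, for some real $d>2$ and $\kappa>0$,
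\begin{equation}\label{iso}
|\partial_E A|\geq\kappa|A|^{1-1/d}\qquad\mbox{for all finite }A\subset V,
\end{equation}
where $\partial_EA$ is the set of edges with exactly one endpoint in $A$.

\begin{thm}\label{main}
For any environment $p$ on $G$, the following are equivalent.
\begin{description}
\item{\rm (a)} Every local limit of $(G,p)$ has an infinite cluster a.s.
\item{\rm (b)} $\inf_x\theta_x(p)>0$.
\item{\rm (c)} $\inf_x\theta_x(sp)>0$ for some $s<1$.
\end{description}
\end{thm}

\begin{thm}\label{homog}
Let $p$ be an environment on $\Z^d$, $d\geq3$, that satisfies {\rm (a)}, and let
$Y$ have law $\P_p$. Then
\begin{description}
\item{\rm (i)} $Y$ has exactly one infinite cluster a.s.
\item{\rm (ii)} There is a constant $s<1$ with $p_c(Y)\leq s$ a.s.
\item{\rm (iii)} For some $L$, the slab $\Z^2\times\{0,\ldots,L\}^{d-2}$ a.s.\
contains an infinite path of $Y$.
\item{\rm (iv)} For every $q<1$ and all large $n$, the renormalized process
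$\tilde Y_n$ dominates $q$-Bernoulli site percolation.
\end{description}
\end{thm}

The process in (iv) is defined as follows. Write $\Lambda(x,n)=x+[-n,n]^d$, and
let $\partial\Lambda(x,n)$ be the set of its vertices at $L^\infty$-distance $n$
from $x$. A site $z$ belongs to $\tilde Y_n$ if $Y$ connects $\Lambda(nz,n)$ to
$\partial\Lambda(nz,5n)$, and only one cluster of $Y\cap\Lambda(nz,4n)$ meets
both $\Lambda(nz,2n)$ and $\partial\Lambda(nz,4n)$. For neighboring sites of
$\tilde Y_n$, these clusters intersect.

In particular, if $p_c(Y(X,\epsilon))=1$, then some limit $X'$ of translates of
$X$ is such that all clusters of $Y(X',\epsilon)$ are finite. So the feature
that Benjamini, H\"aggstr\"om and Schramm saw in their example is present in
every example.

Constant environments give a form of the Benjamini--Schramm conjecture for
graphs without symmetry. Call $G$ {\bf repetitive} if every rooted ball of $G$
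has an isomorphic copy within bounded distance of every vertex. The graphs of
repetitive tilings of $\R^3$, such as the icosahedral Penrose tilings, are
examples.

\begin{cor}\label{crit}
Some local limit of $G$ has no infinite cluster at the parameter $p_c(G)$. If
$G$ is repetitive, then the local limits $G'$ that have no infinite cluster at
$p_c(G')$ contain a dense $G_\delta$ subset of the space of all local limits.
\end{cor}

A quasi-transitive graph has no local limit other than itself, so for such
graphs satisfying (\ref{iso}) we recover $\theta(p_c)=0$.

All of this follows from a finite-size criterion. Let $B(x,n)$ be the ball of
radius $n$ around $x$, let $\partial B(x,n)$ be the corresponding sphere, and
write $A\lr B$ if an open path, possibly of length $0$, joins $A$ to $B$.

\begin{thm}\label{fsc}
For every $c\in(0,1)$ there is $n=n(c,\epsilon,\Delta,d,\kappa)$ with the
following property. If $U\subset V$ is finite and
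$\P_p(x\lr\partial B(x,n))\geq c$ for all $x\in U$, then
$\P_p(x\lr V\setminus U)\geq c/2$ for all $x\in U$.
\end{thm}

\begin{rem}
{\rm
The closest earlier result is the criterion of Wu and Yang (2026), for constant
$p$ on $\Z^d$. It starts from boxes that meet large clusters with probability
close to $1$. In the symmetric case such boxes come for free from the zero-one
law, which gives what Schonmann (1999) calls uniform percolation. The main
point here is that $c$ may be arbitrarily small. This is achieved by an
extremal argument over all environments at once (Lemma \ref{tight}), and it is
what allows us to start from the purely qualitative hypothesis (a). }
\end{rem}

\begin{rem}
{\rm
Some geometric assumption is needed, as $G=\Z$ with $p\equiv1$ shows. Our proof
requires $d>2$, and we do not know whether Theorem \ref{main} holds for all
$d>1$, or even on $\Z^2$. For $p\equiv1$ the theorem says that $p_c(G)<1$, which
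also follows from Easo, Severo and Tassion (2025). }
\end{rem}

\section{Proofs}

We rely on two recent inequalities. Both hold on any finite graph whose edges
are open independently, with arbitrary probabilities in $[0,1]$.

The first is the {\bf separation inequality} of Wu and Yang (2026, equation
(3.1)). Fix $N$, and call a cluster large if it has at least $N$ vertices. For
vertex sets $A,B,M$, let $D$ be the event that there are two distinct large
clusters, one meeting $A$ and the other meeting $B$. Let $W$ be the event that
$M$ meets no large cluster. Then
\begin{equation}\label{sep}
\P(D\cap W)\leq\P(W)^{1/3}\,\P(D)\,.
\end{equation}
To {\bf wire} a set means to join its vertices to a new vertex by edges that are
always open. By attaching $N$ always open pendant edges to the new vertex, with
$N$ large, we can arrange that the large clusters are exactly those containing
one of some chosen wired sets.

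The second is the {\bf path inequality} of Feng (2026, Theorem 2). If
$o\notin A$ and $\P(o\lr A)>0$, then for every vertex set $T$,
\begin{equation}\label{path}
\P(o\nlr T\mid o\lr A)\leq\max_\gamma\P(\gamma\nlr T)^{1/3},
\end{equation}
where $\gamma$ runs over the vertex sets of self-avoiding paths from $o$ to $A$.
As Feng notes, this implies a version of the Kozma--Nitzan inequality: since
$\gamma$ ends in $A$ and $(1-b)^{1/3}\leq1-b/3$,
\begin{equation}\label{glue}
\P(o\lr T)\geq\tfrac13\,\P(o\lr A)\min_{a\in A}\P(a\lr T)\,.
\end{equation}

A {\bf target} is a set $T\subset V$ with finite complement. Whenever we use
(\ref{sep})--(\ref{glue}), the events involved depend on finitely many edges,
and the inequalities are applied in a sufficiently large finite subgraph of
$G$. Constants may depend on $\epsilon,\Delta,d,\kappa$, but not otherwise on
$G$.

Given a target $T$, a nonempty set $S\subset V\setminus T$ and an integer
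$K\geq1$, we use the notation $F=\{S\nlr T\}$, $B_y=B(y,K)$ and
\begin{eqnarray*}
h(A,B)&=&\P\bigl(F\cap(\{A\lr S,\,B\lr T\}\cup\{B\lr S,\,A\lr T\})\bigr),\\
g(y)&=&h\bigl(B(y,K+1),B(y,K+1)\bigr).
\end{eqnarray*}
Let $O_y$ be the event that all edges inside $B(y,K+1)$ are open. Opening these
edges cannot create $F$, and it destroys $F$ on the event defining $g(y)$.
Therefore
\begin{equation}\label{gbound}
g(y)\leq\P(F)-\P(F\mid O_y)=\frac{|{\rm Cov}({\bf 1}_F,{\bf 1}_{O_y})|}{\P(O_y)}\,.
\end{equation}
Split $V$ into a bounded number of classes so that the balls $B(y,K+1)$ within a
class are disjoint. Within a class, the variables ${\bf 1}_{O_y}-\P(O_y)$ are
orthogonal and have norm at most $1$. Also, $\P(O_y)$ is bounded below because
$p\geq\epsilon$. Bessel's inequality thus gives
\begin{equation}\label{l2}
\sum_{y\in V}g(y)^2\leq C_K,
\end{equation}
with $C_K$ independent of $p$, $S$ and $T$. This takes the place of the two-arm
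estimate of Aizenman, Kesten and Newman (1987).

The next three lemmas will give a lower bound on the same sum. The first
combines the middle-box inequality of Wu and Yang with the usual chaining
argument for quasi-metrics; compare Paluszy\'nski and Stempak (2009).

\begin{lemma}\label{chain}
For every $\alpha\in(0,1)$ there are $\delta_\alpha>0$ and $C_\alpha\geq1$,
depending only on $\alpha$, such that the following holds. If
$x_0,\ldots,x_k$ is a path in $G$ with $k\geq1$, and
$\P(B_{x_j}\nlr S\cup T)\leq\delta_\alpha$ for $0<j<k$, then
\[
h(B_{x_0},B_{x_k})\leq C_\alpha\Bigl(\sum_{i<k}g(x_i)^\alpha\Bigr)^{1/\alpha}.
\]
\end{lemma}

\noindent
{\bf Proof:}
Choose $\delta_\alpha$ so small that $\lambda=(1-\delta_\alpha^{1/3})^{-1}$
satisfies $\lambda^22^{1-1/\alpha}<1$, and then $C_\alpha$ so that
$\lambda^2(2^{1-1/\alpha}C_\alpha+1)\leq C_\alpha$. Wire $S$ and $T$, and make
their clusters the large ones. In (\ref{sep}) we then have $\P(D)=h(A,B)$ and
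$W=\{M\nlr S\cup T\}$. On $D\setminus W$, one of the events defining $h(A,M)$
and $h(M,B)$ occurs. Hence
\begin{equation}\label{tri}
h(A,B)\leq\lambda\bigl(h(A,M)+h(M,B)\bigr)
\quad\mbox{if }\ \P(M\nlr S\cup T)\leq\delta_\alpha.
\end{equation}

We use induction on $k$. Since $h(B_{x_i},B_{x_{i+1}})\leq g(x_i)$, the case
$k=1$ is clear. Let $\sigma=\sum_{i<k}g(x_i)^\alpha$, and pick
$j\in\{0,\ldots,k-1\}$ so that the terms with $i<j$ and the terms with $i>j$
each sum to at most $\sigma/2$. Apply (\ref{tri}) with $M=B_{x_j}$, unless
$j=0$, and with $M=B_{x_{j+1}}$, unless $j+1=k$. By the induction hypothesis,
\[
h(B_{x_0},B_{x_k})\leq\lambda^2\bigl(2C_\alpha(\sigma/2)^{1/\alpha}
+\sigma^{1/\alpha}\bigr)\leq C_\alpha\sigma^{1/\alpha}.
\]
\Cox

\medskip\noindent
The second lemma is a quantitative relative of a three-point theorem of Gladkov
(2024).

\begin{lemma}\label{three}
Suppose that $\P(S\lr T)\geq c$. For a finite set $B$, let $H$ be the event
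that exactly one of $S\lr T$ and $B\lr T$ occurs. Then
\[
\P(B\nlr S\cup T)\leq\frac3c\,\P(H)\,.
\]
\end{lemma}

\noindent
{\bf Proof:}
We may assume that $B$ is disjoint from $S\cup T$. Wire each of the three sets,
and this time make the clusters of $S$ and $B$ the large ones. Apply
(\ref{sep}) with $A=S$ and $M=T$. Then $\P(W)^{1/3}\leq1-c/3$ and
$D\setminus W\subset H$, while $Q=D\cap W$ is the event that no two of the three
sets are connected. So $\P(Q)\leq(1-c/3)(\P(Q)+\P(H))$, which is the same as
$\P(Q)+\P(H)\leq3\P(H)/c$. Finally, $\{B\nlr S\cup T\}\subset Q\cup H$.
\Cox

\medskip\noindent
The third is the standard passage from isoperimetry to capacity.

\begin{lemma}\label{mod}
Let $1\leq q<d$ and $\rho:V\to[0,\infty)$. If $\sum_{i<k}\rho(x_i)\geq1$ for
every path $x_0,\ldots,x_k$ from $S$ to $T$, then
$\sum_y\rho(y)^q\geq c_q|S|^{1-q/d}$, where $c_q>0$ does not depend on $S$, $T$
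or $\rho$.
\end{lemma}

\noindent
{\bf Proof:}
Let $\ell(x)$ be the infimum of $\sum_{i<k}\rho(x_i)$ over paths from $S$ to
$x$. For $0\leq t<1$, the set $A_t=\{x\st\ell(x)\leq t\}$ contains $S$ and lies
in the finite set $V\setminus T$. Let
$t_j=\inf\{t\in[0,1)\st|A_t|\geq2^j|S|\}$, with $\inf\emptyset=1$. An edge from
$x$ leads out of $A_t$ for a set of times $t$ of length at most $\rho(x)$. By
(\ref{iso}) and H\"older's inequality,
\[
(t_{j+1}-t_j)\,\kappa\,(2^j|S|)^{1-1/d}
\leq\int_{t_j}^{t_{j+1}}|\partial_EA_t|\,dt
\leq\Delta\|\rho\|_q\,(2^{j+1}|S|)^{1-1/q}.
\]
Since $\sum_j(t_{j+1}-t_j)=1$ and $q<d$, it follows that
$1\leq C\|\rho\|_q|S|^{1/d-1/q}$.
\Cox

\medskip\noindent
We come to the main step. Call $(G,p,T)$ {\bf $c$-good} if
$\P_p(x\lr T)\geq c$ for every vertex $x$. With $\epsilon,\Delta,d,\kappa$
fixed, define
\[
f_c(m)=\sup\bigl\{\P_p(S\nlr T)\st(G,p,T)\mbox{ is $c$-good},\ |S|\geq m\bigr\}.
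\]
Lemma \ref{chain} needs balls that are connected with probability close to $1$,
whereas goodness only provides probability $c$. The idea is to take a set $S$
that is nearly as likely to be cut off from $T$ as any large set can be. A ball
that is usually cut off when $S$ is can then hardly be cut off otherwise, and
Lemma \ref{three} provides the missing estimate.

\begin{lemma}\label{tight}
For every $c>0$, we have $f_c(m)\to0$ as $m\to\infty$.
\end{lemma}

\noindent
{\bf Proof:}
The sequence $f_c(m)$ is nonincreasing. Suppose that its limit $f$ is positive.
As $d>2$, we can fix $\alpha\in(0,1)$ with $q=2/\alpha<d$. Let
$\zeta=\min\{c\delta_\alpha/12,\,f/3\}$, and fix $K$ with
$f_c(K)\leq f+\zeta$. For an arbitrarily large $m$, choose a $c$-good $(G,p,T)$
and a set $S$ with $|S|\geq m$ and $\P(F)\geq f-\zeta$. Put
\[
a(y)=\P(F,\ B_y\lr T)\,.
\]
Since $|B_y|\geq K$, we have $\P(B_y\nlr T)\leq f+\zeta$. The probability that
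exactly one of $S$ and $B_y$ is connected to $T$ equals
\[
2a(y)+\P(B_y\nlr T)-\P(F)\leq2a(y)+2\zeta\,.
\]
By Lemma \ref{three},
\begin{equation}\label{key}
a(y)\leq\zeta\quad\mbox{implies}\quad
\P(B_y\nlr S\cup T)\leq12\zeta/c\leq\delta_\alpha.
\end{equation}

Let $x_0,\ldots,x_k$ be a path from $S$ to $T$. Then $a(x_k)=\P(F)>\zeta$, so
there is a first index $l$ with $a(x_l)>\zeta$. Because $x_0\in S$,
\[
h(B_{x_0},B_{x_l})\geq a(x_l)>\zeta\,.
\]
If $l=0$, this gives $g(x_0)>\zeta$. If $l\geq1$, then (\ref{key}) lets us
apply Lemma \ref{chain} to $x_0,\ldots,x_l$. In both cases
$\sum_{i<k}g(x_i)^\alpha\geq(\zeta/C_\alpha)^\alpha$. Lemma \ref{mod}, applied
to $\rho=(C_\alpha g/\zeta)^\alpha$, now gives
\[
\sum_yg(y)^2\geq c_q(\zeta/C_\alpha)^2\,m^{1-q/d}.
\]
Since $K$ was fixed before $m$, this contradicts (\ref{l2}).
\Cox

\medskip\noindent
{\bf Proof of Theorem \ref{fsc}:}
Choose $n$ with $f_{c/2}(n)\leq4^{-3}$, and let $T=V\setminus U$. For
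$t\in[0,1]$, put $p^t=p+t(1-p)$ and
\[
\mu(t)=\min_{x\in U}\P_{p^t}(x\lr T)\,.
\]
Suppose that $\mu(t)\geq c/2$, so that $(G,p^t,T)$ is $(c/2)$-good. Every path
from $x$ to $\partial B(x,n)$ has more than $n$ vertices. By (\ref{path}), for
$x\in U$,
\[
\P_{p^t}(x\lr T)\geq\tfrac34\,\P_{p^t}(x\lr\partial B(x,n))\geq\tfrac34c\,.
\]
Thus $\mu$ takes no value in $[c/2,3c/4)$. It is continuous and $\mu(1)=1$, so
$\mu(0)\geq3c/4$.
\Cox

\medskip\noindent
Letting $U$ increase to $V$, we see that, with $n=n(c)$ as in the theorem,
\begin{equation}\label{inf}
\inf_x\P_p(x\lr\partial B(x,n))\geq c\quad\mbox{implies}\quad
\inf_x\theta_x(p)\geq c/2\,.
\end{equation}

\noindent
{\bf Proof of Theorem \ref{main}:}
Clearly (c) implies (b). If (b) holds, the root of any local limit is connected
to every distance with probability at least $\inf_x\theta_x(p)$, and the zero-one
law gives (a).

Assume (b), and let $2c=\inf_x\theta_x(p)$. Take $n=n(c)$, with $\epsilon/2$ in
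place of $\epsilon$. Balls of radius $n$ have boundedly many edges, so for some
$s\in[1/2,1)$ we have $\P_{sp}(x\lr\partial B(x,n))\geq c$ for all $x$. Now
(\ref{inf}) gives (c).

It remains to show that if $\inf_x\theta_x(p)=0$, then (a) fails. A vertex with
small $\theta_x$ need not help, since its cluster may be stopped only very far
away. We need a vertex that is poorly connected at many prescribed scales
simultaneously. Define recursively
\[
c_i=2^{-i}\prod_{l=1}^{i-1}\frac{c_l}{2^{i+2}}\,,\qquad
b_{i,j}=c_i\prod_{l=j}^{i-1}\frac{2^{i+2}}{c_l}\qquad(1\leq j\leq i),
\]
so that $c_i=b_{i,i}\leq b_{i,i-1}\leq\cdots\leq b_{i,1}=2^{-i}$. Let
$n_i=n(c_i)$, and call $z$ {\bf $i$-weak} if
$\P(z\lr\partial B(z,n_i))<c_i$. By (\ref{inf}), there are $i$-weak vertices
for every $i$.

Fix $J$. We construct $z_J,z_{J-1},\ldots,z_1$ so that, with
$T_i=V\setminus B(z_i,n_i-1)$,
\begin{equation}\label{nest}
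\P(z_j\lr T_i)\leq b_{i,j}\qquad\mbox{for }j\leq i\leq J\,.
\end{equation}
Let $z_J$ be any $J$-weak vertex. Given $z_J,\ldots,z_{j+1}$, put
\[
A_i=\{z\st\P(z\lr T_i)>b_{i,j}\}\quad(j<i\leq J),\qquad
U=V\setminus\bigcup_{j<i\leq J}A_i\,.
\]
The set $U$ contains $z_{j+1}$, and it is finite because $T_J\subset A_J$. We
claim that it contains a $j$-weak vertex. If not, Theorem \ref{fsc} gives
$\P(z_{j+1}\lr V\setminus U)\geq c_j/2$. Then
$\P(z_{j+1}\lr A_i)\geq2^{-i}c_j$ for some $i>j$, and by (\ref{glue}),
\[
\P(z_{j+1}\lr T_i)\geq\tfrac13\,2^{-i}c_j\,b_{i,j}=\tfrac43\,b_{i,j+1},
\]
contrary to (\ref{nest}). So we may take $z_j$ to be a $j$-weak vertex of $U$,
and (\ref{nest}) holds for $j$.

The last vertex satisfies $\P(z_1\lr T_i)\leq2^{-i}$ for all $i\leq J$. In
particular $z_1\notin T_i$, so $\partial B(z_1,2n_i)\subset T_i$ and
\[
\P(z_1\lr\partial B(z_1,2n_i))\leq2^{-i}\qquad\mbox{for all }i\leq J\,.
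\]
The radii $n_i$ do not depend on $J$. By compactness, these vertices give a
local limit along some sequence $J\to\infty$, and the cluster of its root is
a.s.\ finite. The limit is connected and its edge probabilities are at least
$\epsilon$, so by Harris' inequality all its clusters are a.s.\ finite.
\Cox

\medskip\noindent
{\bf Proof of Corollary \ref{crit}:}
We have $p_c(G)\geq1/\Delta$, and (c) fails for $p\equiv p_c(G)$. Hence (a)
fails too.

Now let $G$ be repetitive, and let $p^*$ be the supremum of $p_c(G')$ over its
local limits. Condition (c) fails for $p\equiv p^*$, since otherwise all local
limits would percolate at $sp^*$. So the set $\cal N$ of local limits that do not
percolate at $p^*$ is nonempty, and each of its members has critical
probability $p^*$. It is a $G_\delta$ set, because the percolation probability
of the root is a decreasing limit of continuous functions. It is dense, because
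it is invariant under moving the root, and every local limit contains a copy of
every ball of $G$.
\Cox

\medskip\noindent
We turn to Theorem \ref{homog}. From now on $G=\Z^d$, and constants may depend
on $p$. By Theorem \ref{main}, we can fix $1/2\leq s_0<s_1<1$ with
$c=\inf_x\theta_x(s_0p)>0$. We first show that the infinite clusters leave only
small holes.

\begin{lemma}\label{holes}
There is $c'>0$ such that
$\P_{s_1p}(\Lambda(x,r)\nlr\infty)\leq\exp(-c'r^{3/2})$ for all $x$ and $r$.
\end{lemma}

\noindent
{\bf Proof:}
Take $\alpha=2/3$, and use Lemma \ref{tight}, with $\epsilon/2$ in place of
$\epsilon$, to fix $K$ with $f_c(K)\leq\delta_\alpha$. Let $S=\Lambda(x,r)$, let
$T$ be the complement of a larger box, and work under $\P_{sp}$ with
$s\in[s_0,s_1]$. Lemma \ref{chain} applies to every path from $S$ to $T$, and
for such a path $h(B_{x_0},B_{x_k})=\P(F)$. Lemma \ref{mod} with $q=3/2$ gives
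\[
\sum_yg(y)\geq\frac{c_q}{C_\alpha}\,\P(F)\,|S|^{1-3/(2d)}
\geq\frac{c_q}{C_\alpha}\,\P(F)\,r^{3/2}.
\]
Opening the edges of $B(y,K+1)$ one at a time in (\ref{gbound}), we get
\[
g(y)\leq\P(O_y)^{-1}\sum_{e\subset B(y,K+1)}\P(e\mbox{ is pivotal for }F)\,.
\]
By Russo's formula, therefore,
\[
-\frac{d}{ds}\P_{sp}(F)=\sum_ep_e\,\P_{sp}(e\mbox{ is pivotal for }F)
\geq c''r^{3/2}\,\P_{sp}(F)\,.
\]
Integrate from $s_0$ to $s_1$, and let the larger box increase to $\Z^d$.
\Cox

\medskip\noindent
Couple $Y$, independently for each edge, so that $Y\supset Y_0\cup Z$. Here $Y_0$
has law $\P_{s_1p}$, and $Z$ is an independent $\epsilon'$-Bernoulli percolation
with $\epsilon'=(1-s_1)\epsilon$. Given $x$ and $n$, let
$r=\lceil(\log n)^{3/4}\rceil$, and call a cluster of $Y_0\cap\Lambda(x,4n)$
{\bf long} if it meets $\partial\Lambda(x,4n)$. Let $E_n(x)$ be the event that
\begin{description}
\item{(1)} for each $y\in\Lambda(x,3n)$, a path of $Y_0$ joins $\Lambda(y,r)$ to
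$\partial\Lambda(x,5n)$;
\item{(2)} all long clusters that meet $\Lambda(x,2n)$ lie in a single cluster
of $(Y_0\cup Z)\cap\Lambda(x,4n)$.
\end{description}
The proof of the next lemma is the halving argument of Benjamini and Tassion
(2017), adapted to small holes as in Duminil-Copin, Goswami, Rodriguez and
Severo (2023).

\begin{lemma}\label{halve}
$\inf_x\P(E_n(x))\to1$ as $n\to\infty$.
\end{lemma}

\noindent
{\bf Proof:}
Since $r^{3/2}/\log n\to\infty$, Lemma \ref{holes} shows that (1) holds with
probability tending to $1$, uniformly in $x$. Condition on a configuration $Y_0$
for which it holds. Let $w=\lfloor\sqrt n\rfloor$ and $V_i=\Lambda(x,3n-iw)$ for
$0\leq i\leq w$. Let $Z_i$ consist of the edges of $Z$ with both endpoints in
$V_0\setminus V_i$. Divide the long clusters that meet $V_i$ into classes,
according to their connectivity in $(Y_0\cup Z_i)\cap\Lambda(x,4n)$, and let
$N_i$ be the number of classes. We claim that for large $n$,
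\begin{equation}\label{half}
\P\bigl(N_{i+1}>\max\{1,N_i/2\}\mid Y_0,Z_i\bigr)\leq(8n+1)^de^{-n^{1/3}}.
\end{equation}
This suffices, since $N_0\leq(8n+1)^d<2^w$ and $V_w\supset\Lambda(x,2n)$.

Call a class of stage $i$ deep if one of its clusters meets $V_{i+1}$. If at
most one class is deep, then $N_{i+1}\leq1$. Otherwise, fix a deep class
$\cal C$, and consider an $m$ for which the $(r+1)$-neighborhood of
$\partial\Lambda(x,m)$ in the $L^\infty$-distance lies in
$V_i\setminus V_{i+1}$. The set $\partial\Lambda(x,m)$ is connected, and it
meets both $\cal C$ and another class. By (1), $\Lambda(y,r)$ meets some class
for each $y\in\partial\Lambda(x,m)$. Hence, for some such $y$, the box
$\Lambda(y,r+1)$ meets both $\cal C$ and another class. The edges of $Z$ in this
box join the two with probability at least
$(\epsilon')^{2d(r+1)}=n^{-o(1)}$. Varying $m$ gives $n^{1/2-o(1)}$ disjoint
boxes of this kind, so $\cal C$ fails to be joined to another class with
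probability at most $e^{-n^{1/3}}$. If every deep class is joined to another
class, then each cluster of $(Y_0\cup Z_{i+1})\cap\Lambda(x,4n)$ that is counted
in $N_{i+1}$ contains at least two classes of stage $i$. This proves
(\ref{half}).
\Cox

\medskip\noindent
{\bf Proof of Theorem \ref{homog} (ii):}
An $s_0$-Bernoulli percolation on $Y$ has law $\P_{s_0p}$, and so it has an
infinite cluster a.s. By Fubini's theorem, $p_c(Y)\leq s_0$ a.s.
\Cox

\medskip\noindent
{\bf Proof of Theorem \ref{homog} (iii):}
By a Peierls argument, there is $q_0<1$ such that $q_0$-Bernoulli site
percolation has an infinite cluster in $\Z^2$, and connects any two sites of any
square, within that square, with probability at least $1/2$. Say that $z$ is
{\bf occupied} if $E_n(nz)$ occurs. This depends only on the edges in
$\Lambda(nz,5n)$, so the range of dependence does not grow with $n$. By Lemma
\ref{halve} and Liggett, Schonmann and Stacey (1997), we can fix $n=n_0$ so that
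the occupied sites dominate $q_0$-Bernoulli site percolation.

Let $z$ and $z'$ be occupied neighbors. A path of $Y_0$ from $\Lambda(n_0z,r)$
to $\partial\Lambda(n_0z,5n_0)$ shows that its starting point lies in both of
the clusters provided by (2). So a path of occupied sites $z$ yields a connected
subgraph of $Y$ that lies in the union of the boxes $\Lambda(n_0z,4n_0)$ and
meets each of them. An infinite occupied path in $\Z^2\times\{4\}^{d-2}$ gives
(iii) with $L=8n_0$.
\Cox

\medskip\noindent
{\bf Proof of Theorem \ref{homog} (i) and (iv):}
We use an exploration familiar from Bernoulli percolation; see Grimmett (1999,
Section 7.4). For $m\geq5$ and $z_0\in\Z^d$, consider the shell
\[
R=\bigcup_{z\in\partial\Lambda(z_0,m)}\Lambda(n_0z,4n_0)
=\bigl\{y\st n_0(m-4)\leq|y-n_0z_0|_\infty\leq n_0(m+4)\bigr\}.
\]
Since $d\geq3$, one can pass between any two sites of $\partial\Lambda(z_0,m)$ in
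at most $3d$ moves, each within a two-dimensional square contained in
$\partial\Lambda(z_0,m)$. By Harris' inequality for the dominated site process,
any two of the boxes making up $R$ are connected in $Y\cap R$ with probability
at least $2^{-3d}$. Requiring in addition that all edges of these two boxes be
open, and using Harris' inequality for $Y$, we obtain
\[
\P(u\lr v\mbox{ in }R)\geq c_*>0\qquad\mbox{for all }u,v\in R,
\]
with $c_*$ independent of $m$ and $z_0$.

Let $R_1,\ldots,R_k$ be disjoint concentric shells surrounding two vertices $u$
and $v$, listed from the inside out. Let $Q_j$ be the box formed by $R_j$ and
its interior. Let $H_j$ be the event that $u$ and $v$ are in distinct clusters
of $Y\cap Q_j$, both reaching $\partial Q_j$. Reveal the edges of $Q_j$ that do
not lie in $R_j$. For $H_j$ to occur, $H_{j-1}$ must occur, and the revealed
edges must join $u$ and $v$ to some vertices $u',v'\in R_j$. These are connected
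in $R_j$ with conditional probability at least $c_*$. Thus
$\P(H_k)\leq(1-c_*)^k$, and letting $k\to\infty$ gives (i).

For large $n$, there are at least $n/(10n_0)$ disjoint concentric shells between
$\Lambda(nz,2n)$ and $\partial\Lambda(nz,4n)$. Summing over
$u,v\in\Lambda(nz,2n)$ and using Lemma \ref{holes}, we get
\[
\P(z\notin\tilde Y_n)\leq e^{-c'n^{3/2}}+(4n+1)^{2d}(1-c_*)^{n/(10n_0)}.
\]
This tends to $0$ uniformly in $z$. The range of dependence of $\tilde Y_n$ is
bounded, so (iv) follows from the Liggett--Schonmann--Stacey theorem.
\Cox

\section{An example}

We end by showing that the local limits in Corollary \ref{crit} cannot be
replaced by $G$ itself, however large $d$ is. The example is of a well-known
kind; see Lyons (1992).

Let $G$ be a rooted tree with $N_n$ vertices at level $n$, in which the vertices
at level $n$ have three children if $N_n<2^nn^2$, and two children otherwise.
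Then $N_n/(2^nn^2)$ is bounded away from $0$ and $\infty$ for $n\geq1$. Every
finite set satisfies $|\partial_EA|\geq|A|$, so (\ref{iso}) holds for all $d$.

Let $M_n$ be the number of vertices at level $n$ that are connected to the root.
For $p<1/2$ we have $\E M_n=p^nN_n\to0$. Two independent uniform vertices at
level $n$ have the same ancestor at level $k$ with probability $1/N_k$, so for
$p=1/2$,
\[
\frac{\E M_n^2}{(\E M_n)^2}\leq\sum_{k=0}^\infty\frac{2^k}{N_k}<\infty\,.
\]
Hence $p_c(G)=1/2$, and $G$ has infinite clusters at its critical point. The
levels with three children become arbitrarily far apart, so the $3$-regular tree
is a local limit of $G$. It has no infinite cluster at $1/2$, in agreement with
Corollary \ref{crit}.

\end{document}
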